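# Universality of symmetric power L-functions beyond the line Re s = 1 − 1/d

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Wu proved that the symmetric power L-functions of degree $d\le 5$ are universal in the strip $1-1/d<\Re s<1$. The line $\Re s=1-1/d$ is the limit of the mean value theorem for Dirichlet polynomials. We pass this line unconditionally in every degree $d\ge4$, and we widen the strip for the Rankin–Selberg L-functions accordingly. The main step is a power saving in the $t$-aspect second moment of standard L-functions of level one on $GL(d)$.

## 1. Introduction

Let $f$ be a holomorphic Hecke eigencuspform for $SL_2(\mathbb Z)$, with Satake parameters $\alpha_p^{\pm1}$. Put
$$L_m(s)=L(s,\mathrm{sym}^mf)=\prod_p\prod_{j=0}^m(1-\alpha_p^{m-2j}p^{-s})^{-1},\qquad L_0=\zeta .$$
The Clebsch–Gordan formula gives
$$L(s,\mathrm{sym}^af\times\mathrm{sym}^bf)=\prod_{r=0}^{\min(a,b)}L_{a+b-2r}(s).\tag{1.1}$$

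Write $\mathbb D(\sigma_0)=\{s:\sigma_0<\Re s<1\}$. Functions $F_1,\dots,F_r$ are *jointly universal* in $\mathbb D(\sigma_0)$ if
$$\liminf_{T\to\infty}\frac1T\operatorname{meas}\Big\{t\in[0,T]:\max_j\max_{s\in K_j}|F_j(s+it)-g_j(s)|<\varepsilon\Big\}>0$$
for every $\varepsilon>0$, all compact sets $K_j\subset\mathbb D(\sigma_0)$ with connected complement, and all non-vanishing continuous $g_j$ on $K_j$ that are holomorphic in the interior. For $r=1$ we say *universal*.

### Previously known results

- Li and Wu [LW] proved, for $m\le4$, that $L_m$ is universal in $\mathbb D(1-\frac1{m+1})$ and that $L(s,\mathrm{sym}^mf\times\mathrm{sym}^mf)$ is universal in $\mathbb D(1-\frac1{(m+1)^2})$. The case of $L_1$ is due to Laurinčikas and Matsumoto. Mishou obtained $\mathbb D(2/3)$ for $f\times f$. See the survey [M].
- Nagoshi and Steuding [NS] proved universality in $\mathbb D(\max(\frac12,1-\frac1d))$ for functions of degree $d$ in the Selberg class that satisfy a prime number theorem. Lee, Nakamura and Pańkowski [LNP] proved a joint version.
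- Newton and Thorne [NT] proved that every $\mathrm{sym}^mf$ is cuspidal automorphic. With [LNP] and (1.1), this gives, for all $m$, the strip $\mathbb D(1-\frac1{m+1})$ for $L_m$ and the strip $\mathbb D(1-\frac1{2m+1})$ for its Rankin–Selberg square.

The line $1-1/d$ comes from the classical bound $\int_0^T|L(\frac12+it)|^2dt\ll T^{d/2+\varepsilon}$. In degree three, Dasgupta, Leung and Young [DLY], improving on Pal, obtained $T^{4/3+\varepsilon}$. This replaces $2/3$ by $5/8$ for the forms they treat. For $m\ge3$, I know of no universality or mean-square theorem for $L_m$ to the left of $1-\frac1{m+1}$. Li and Wu ask for such an improvement in Remark (iii) after their Theorem 1.

### New results

**Theorem 1.** For $m\ge3$ put
$$\sigma_m=1-\frac1{m+1}-\frac1{6(m+1)(3m+1)}.$$

1. The functions $L_0,L_1,\dots,L_m$ are jointly universal in $\mathbb D(\sigma_m)$. In particular, $L(s,\mathrm{sym}^mf)$ is universal there.
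2. If $a+b\ge3$, then $L(s,\mathrm{sym}^af\times\mathrm{sym}^bf)$ is universal in $\mathbb D(\sigma_{a+b})$.

The left edges of the strips compare as follows.

| Function | Li–Wu | From [LNP], [NT] | Theorem 1 |
|---|---|---|---|
| $\mathrm{sym}^3f$ | $3/4$ | $3/4$ | $3/4-1/240$ |
| $\mathrm{sym}^4f$ | $4/5$ | $4/5$ | $4/5-1/390$ |
| $\mathrm{sym}^2f\times\mathrm{sym}^2f$ | $8/9$ | $4/5$ | $4/5-1/390$ |
| $\mathrm{sym}^4f\times\mathrm{sym}^4f$ | $24/25$ | $8/9$ | $8/9-1/1350$ |

We do not reach the conjectured strip $\mathbb D(1/2)$, and we claim nothing new for $L_1$, $L_2$ or $f\times f$.

Theorem 1 rests on the following estimate, which does not use the Ramanujan conjecture.

**Theorem 2.** Let $d\ge4$ and $\delta=1/(18d-12)$. Let $\Pi$ be a cuspidal automorphic representation of $GL_d(\mathbb A_{\mathbb Q})$ with trivial central character, unramified at every prime, and with $\Pi_\infty$ tempered or spherical. Write $L(s,\Pi)=\sum\lambda(m)m^{-s}$. For fixed $\sigma\in[\frac12,1]$ and $T\ge2$,
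$$\int_{-T}^T|L(\sigma+it,\Pi)|^2dt\ll T^{1+\varepsilon}+T^{d(1-\sigma)-\delta+\varepsilon}.\tag{1.2}$$
For $\sigma>1-(1+\delta)/d$,
$$\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|L(\sigma+it,\Pi)|^2dt=\sum_m|\lambda(m)|^2m^{-2\sigma}.\tag{1.3}$$
Moreover,
$$L(\tfrac12+it,\Pi)\ll(1+|t|)^{d/4-\delta/2+\varepsilon}.\tag{1.4}$$

Subconvexity on $GL(d)$ is due to Nelson [N], whose theorem covers all levels and also the spectral aspect. His saving in the exponent is $1/(6d^4-4d^3-2d)$. For the representations above, (1.4) saves $1/(36d-24)$.

### Method and credits

For $N$ near $T^{d/2}$, we must show that the arc $|x|\le T/N$ carries only a power-small share of the $L^2$ mass of $\sum_{m\asymp N}\lambda(m)e(mx)$. Rankin–Selberg unfolding expresses the whole mass as a count of primitive lattice vectors $v$, averaged over lattices against $|\varphi|^2$ for a cusp form $\varphi$. We choose $\varphi$ localized at a regular nilpotent element. The arc then sees only those $v$ whose inverse in the algebra $\mathbb R[z]/(z^d)$ is nearly parallel to a short vector of the dual lattice. Such $v$ are rare.

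Localized vectors come from Nelson–Venkatesh [NV] and Nelson [N]. Controlling the cusp by unfolding and duality is also in the spirit of [N]. Thickening a period to an integral over the whole quotient is an idea of Bernstein and Reznikov [BR]. The gap principle in §2 is of the kind used by Jarník and by Bombieri and Pila [BP].

**Notation.** Throughout, $d\ge4$, $n=d-1$ and $e(x)=e^{2\pi ix}$. Vectors are rows, $e_j$ are the standard basis vectors, $E_{jl}$ are the matrix units, and $J=\sum_{j}E_{j,j+1}$. Implied constants may depend on $\Pi$, $\sigma$, $\varepsilon$, fixed test functions and orders of derivatives.

## 2. A lattice point count

Let $\Lambda\subset\mathbb R^d$ be a lattice of covolume one, with dual $\Lambda^*$. Let $\ell(\Lambda)$ be the length of a shortest non-zero vector, and put
$$Y=Y(\Lambda)=1+\ell(\Lambda)^{-1}+\ell(\Lambda^*)^{-1}.$$
By Minkowski's second theorem and transference [Ca], the successive minima of either lattice lie between $Y^{-1}$ and $O(Y)$, and their product is $\asymp1$. We use three standard facts, valid for both lattices.

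- **(L1)** A sublattice of rank $r$ has covolume $\gg Y^{-\min(r,d-r)}$.
- **(L2)** There is a basis with $|b_j|\ll Y$ and $\prod|b_j|\asymp1$. The coordinates of any $x$ with respect to the vectors $b_j/|b_j|$ are then $O(|x|)$.
- **(L3)** If the lattice points in a symmetric convex body $\mathcal C$ span a subspace $E\ne0$, their number is $\ll\operatorname{vol}(\mathcal C\cap E)/\operatorname{covol}(\Lambda\cap E)$.

Fix $C\ge1$, and let $\rho\ge1$ and $1\le\rho'\le\rho^{3/2}$. Call $(v,w)\in\mathbb R^d\times\mathbb R^d$ *admissible* if
$$|v|\le C\rho,\quad |v_d|\ge\rho/C,\quad |w|\le C\rho',\quad |wJ^jv^{T}|\le C\rho'\rho^{-2}\quad(0\le j<n).$$

**Lemma 1.** The number of admissible pairs of primitive vectors in $\Lambda\times\Lambda^*$ is $\ll_{C,d}Y^d\rho^{d-1}\rho'^{2/3}$.

*Proof.* In $\mathcal A=\mathbb R[z]/(z^d)$, identify $v$ with $\sum v_jz^{d-j}$ and $w$ with $\sum w_jz^{j-1}$. Then $wJ^jv^T$ is the coefficient of $z^{n-j}$ in $vw$. For an admissible pair, $v$ is invertible and $|v^{-1}|\asymp1/\rho$. Hence
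$$\operatorname{dist}(w,\mathbb Rv^{-1})\ll\rho'\rho^{-3}.\tag{2.1}$$
Call $w$ a *partner* of $v$ if the pair is counted in the lemma.

*Step 1: each $v$ has $O(Y^{d/2})$ partners.* The partners lie in a cylinder of length $O(\rho')$ and radius $O(\rho'\rho^{-3})$. Every section of this cylinder by a subspace of dimension at least two has volume $\ll\rho'^2\rho^{-3}\le1$. If its lattice points span a line, at most two of them are primitive. Otherwise apply (L3) and (L1).

It remains to show that
$$\#\{v\text{ having a partner}\}\ll Y^{d/2}\rho^{d-1}\rho'^{2/3}.\tag{2.2}$$
By (L3) and (L1), there are $\ll\rho^d+\rho^{d-1}Y^{d/2}$ lattice vectors with $|v|\le C\rho$. This proves (2.2) if $Y>\rho$. Assume from now on that $Y\le\rho$.

*Step 2: slicing into lines.* Take a basis of $\Lambda$ as in (L2), and let $v$ have a partner. The coefficient of $z$ in $\rho z/v$ has size $\asymp1$. So there is a basis vector $b$ for which the coefficient of $z$ in $\rho b/(|b|v)$ has size $\gg1$. We fix $b$ and count the $v$ with this property. By (L2), they lie on $O(\rho^{d-1}|b|)$ lines parallel to $b$.

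Fix such a line and one such point $v_*$ on it. Write $\rho b/(|b|v_*)=c+\xi$, with $c\in\mathbb R$ and $\xi\in z\mathcal A$. The elements
$$f_j=\rho v_*^{-1}\xi^j\qquad(0\le j\le n)$$
form a basis of $\mathcal A$. Its matrix is triangular and bounded, with bounded inverse.

The points to be counted on the line are $v=v_*(1+uc+u\xi)$, where $u\in(|b|/\rho)\mathbb Z$, $u\ll1$ and $|1+uc|\asymp1$. Give $v$ the parameter $\theta=-u/(1+uc)$. These parameters are bounded, and distinct ones differ by $\gg|b|/\rho$. Also $v^{-1}$ is a real multiple of
$$\gamma(\theta)=f_0+\theta f_1+\dots+\theta^nf_n.$$

*Step 3: a gap principle.* Let $R$ be a power of two with $Y^{-1}\ll R\ll\rho'$. Consider the points on the line that have a partner $w$ with $R\le|w|<2R$. By (2.1), there is a multiple $p$ of $w$ with $|p|\asymp1$ and
$$p=\gamma(\theta)+O(\epsilon_R),\qquad\epsilon_R=\rho'\rho^{-3}/R.$$

Suppose that four of these parameters, $\theta_1,\dots,\theta_4$, lie in an interval of length $\eta$ and are mutually at least $C_1\epsilon_R^{1/3}$ apart. Let $q_j$ be the divided difference of $p_1,\dots,p_j$ at $\theta_1,\dots,\theta_j$. Then
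$$q_j=f_{j-1}+\sum_{l\ge j}O(1)f_l+O(C_1^{-3})\qquad(1\le j\le4).$$
Here we use $n\ge3$. If $C_1$ is a large constant, then $|q_1\wedge\dots\wedge q_4|\asymp1$. Newton's interpolation formula therefore gives
$$|p_1\wedge\dots\wedge p_4|\asymp\prod_{j<l}|\theta_j-\theta_l|\ne0.$$
So the four partners are linearly independent, and (L1) gives $Y^{-4}\ll R^4\eta^6$. Thus $\eta\gg(RY)^{-2/3}$.

Cover the range of $\theta$ by $O((RY)^{2/3})$ intervals that are too short to contain such a quadruple. The parameters in each interval lie within $C_1\epsilon_R^{1/3}$ of at most three points. There are therefore $\ll1+\epsilon_R^{1/3}\rho/|b|$ of them. The whole line contributes
$$\ll\sum_R(RY)^{2/3}\Big(1+\frac{(\rho'/R)^{1/3}}{|b|}\Big)\ll(\rho'Y)^{2/3}\Big(1+\frac1{|b|}\Big).$$
Multiplying by the number of lines and using $|b|\ll Y$, we obtain $O(Y^{5/3}\rho^{d-1}\rho'^{2/3})$. This proves (2.2). ∎

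## 3. Standard facts on cusp forms

Let $G=\{g\in GL_d(\mathbb R):|\det g|=1\}$, identified with $GL_d(\mathbb R)/\mathbb R_{>0}$, and let $\Gamma=GL_d(\mathbb Z)$. To $g\in G$ attach the lattice $\Lambda_g=\mathbb Z^dg$. Its dual is $\mathbb Z^dg^{-T}$.

Let $U$ be the group of upper unipotent matrices. Let $H$ be the set of products $h=ak$, with $a=\operatorname{diag}(a_1,\dots,a_d)$ positive of determinant one and $k\in O(d)$. Denote the rows of $k$ by $k_j$, and put
$$y_j=\frac{a_j}{a_{j+1}},\qquad\Delta(h)=\prod_{j=1}^ny_j^j=a_d^{-d},\qquad dh=\prod_{j=1}^ny_j^{-j(d-j)}\frac{dy_j}{y_j}\,dk.$$
Haar measure on $G=UH$ is $du\,dh$. For real $\xi\ne0$ put $\mathbf a(\xi)=\operatorname{diag}(\xi,1,\dots,1)$. Then
$$\Delta(\mathbf a(\xi)h)=|\xi|\Delta(h),\qquad\int_H\phi(\mathbf a(\xi)h)\,dh=|\xi|^n\int_H\phi(h)\,dh.\tag{3.1}$$

The smooth vectors of $\Pi_\infty$ are realized as cusp forms $\varphi$ on $\Gamma\backslash G$, with $L^2$ norm $\|\varphi\|$. Write $[U]=U(\mathbb Z)\backslash U$, and similarly for subgroups of $U$. Let $\psi_m(u)=e(mu_{12}+u_{23}+\dots+u_{nd})$ and $\psi=\psi_1$, and put
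$$W(g)=W_\varphi(g)=\int_{[U]}\varphi(ug)\overline{\psi(u)}\,du.$$
We use three standard consequences of Shintani's formula [S] and Rankin–Selberg theory ([JS, §4]; see also [Co]).

**(F1) Fourier coefficients.** The integral $\int_{[U]}\varphi(ug)\overline{\psi_m(u)}\,du$ vanishes for $m=0$. For integers $m\ne0$ it equals $\lambda(|m|)|m|^{-n/2}W(\mathbf a(m)g)$.

**(F2) Unfolding.** Write $L(s,\Pi\times\widetilde\Pi)/\zeta(ds)=\sum A(m)m^{-s}$. Then $A(m)\ge|\lambda(m)|^2$ and $\sum_{m\le x}A(m)\ll x$. For measurable $\Phi\ge0$,
$$\int_{\Gamma\backslash G}|\varphi(g)|^2\sum_{v\in\Lambda_g\text{ primitive}}\Phi(v)\,dg=\int_H|W(h)|^2\sum_{m\ge1}A(m)\Phi(m^{1/d}e_dh)\,dh.$$

**(F3) The norm.** There is a constant $c_\Pi>0$ such that the measure
$$d\nu=c_\Pi|W(h)|^2\Delta(h)\,dh$$
has total mass $\|\varphi\|^2$. Its image under $h\mapsto k_d$ is uniform on the unit sphere. This is the residue at $s=1$ of (F2) with $\Phi(v)=|v|^{-ds}\phi(v/|v|)$.

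Finally, let $h=ak$ and $X=k^{-1}E_{jl}k$. Differentiating $W(a\exp(tE_{jl})k)$ gives
$$\begin{aligned}W_{X\varphi}(h)&=2\pi i\,y_j\mathbf 1_{l=j+1}W_\varphi(h)&&(j<l),\\ W_{X^r\varphi}(h)&=(y_1\partial_{y_1})^rW_\varphi(h)&&(j=l=1).\end{aligned}\tag{3.2}$$
Although $X$ depends on $k$, it is a combination of the matrix units with bounded coefficients. So (F3), applied to finitely many derivatives of $\varphi$, bounds these functions in mean square.

## 4. A localized cusp form

For a square matrix $X$ put $\tau(X)=\sum_jX_{j,j+1}$.

**Lemma 2.** For every large $Q$ there is a smooth unit vector $\varphi\in\Pi_\infty$ such that
$$\|X\varphi-iQ\tau(X)\varphi\|\ll Q^{1/2},\qquad\|X_1\cdots X_r\varphi\|\ll_rQ^r,\tag{4.1}$$
for all $X,X_1,\dots,X_r$ in a fixed bounded subset of $\mathfrak{gl}_d(\mathbb R)$.

*Proof.* The representation $\Pi_\infty$ is unitarily induced from a tensor product $\varsigma$ of unitary characters of $GL_1(\mathbb R)$ and infinite-dimensional irreducible unitary representations of $GL_2(\mathbb R)$. This is classical in the tempered case. In the spherical case it follows from genericity and [V].

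We first construct vectors satisfying (4.1) in each block. For $GL_1$, any unit vector will do.

For $GL_2$, put $R^\pm=\frac12(E_{11}-E_{22}\pm i(E_{12}+E_{21}))$. There are orthonormal weight vectors $\xi_l$, for all large $l$ of one parity, such that
$$(E_{12}-E_{21})\xi_l=il\xi_l,\qquad R^\pm\xi_l=\mp(l/2+O(1))\xi_{l\pm2}.$$
The sizes follow from the Casimir eigenvalue. The signs are arranged by choosing phases, using $(R^+)^*=-R^-$. Fix a bump function $\phi$ and normalize $\sum_l\phi((l-Q)/\sqrt Q)\xi_l$. Shifting $l$ by $2$ changes this unit vector by $O(Q^{-1/2})$. Since $iQ\tau(R^\pm)=\mp Q/2$ and the centre acts by a fixed scalar, it satisfies (4.1).

Now induce from the block lower triangular parabolic $P$. Let $V$ be the block upper unipotent group, so that the induced representation is realized on $L^2(V,\varsigma)$. Let $\xi$ be the tensor product of the block vectors. With a fixed bump function $\phi$ on $\operatorname{Lie}V$, let $\varphi$ be the normalization of
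$$\exp Z\longmapsto\phi(Q^{1/2}Z)\,e^{iQ\tau(Z)}\,\xi.$$
It is a smooth vector, because it has compact support in the open cell.

For $v\in V$, write $\operatorname{Ad}(v)X=X_P(v)+X_V(v)$ with components in $\operatorname{Lie}P$ and $\operatorname{Lie}V$. If $\delta_P$ is the modular character, then
$$(X\varphi)(v)=d(\delta_P^{1/2}\varsigma)(X_P(v))\varphi(v)+\frac d{dt}\varphi\big(\exp(tX_V(v))v\big)\Big|_{t=0}.$$
On the support we have $v=1+O(Q^{-1/2})$. The functional $\tau$ vanishes on the nilradical of $\operatorname{Lie}P$, and it restricts to the corresponding functional on each block. Hence the two terms are $iQ\tau(X_P(1))\varphi$ and $iQ\tau(X_V(1))\varphi$, up to errors of norm $O(Q^{1/2})$. This is the first estimate.

The displayed operator has smooth coefficients independent of $Q$. Each derivative in $Z$, and each Lie derivative of $\xi$, costs $O(Q)$. Iteration gives the second estimate. ∎

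Fix this $\varphi$ from now on. Then $\nu$ is a probability measure.

**Lemma 3.** We have $\displaystyle\int_{\Gamma\backslash G}Y(\Lambda_g)^d|\varphi(g)|^2dg\ll\log Q$.

*Proof.* By (3.2), (F3) and $\|X\varphi\|\ll Q$, we have $\int y_j^2\,d\nu\ll Q^2$. Let $r\le1$. If $\Delta\ge r^{-d}$, then $\max y_j\ge r^{-2/n}$. Apply (F2) to the indicator function of the ball of radius $r$. Only the terms $m\le r^d\Delta(h)$ contribute, so
$$\int_{\ell(\Lambda_g)\le r}|\varphi|^2dg\ll r^d\,\nu(\Delta\ge r^{-d})\ll r^d\min(1,Q^2r^{4/n}).$$
Summing over dyadic $r$ gives $\int\ell(\Lambda_g)^{-d}|\varphi|^2dg\ll\log Q$.

The form $g\mapsto\varphi(g^{-T})$ belongs to $\widetilde\Pi$, and its first derivatives also have norm $O(Q)$. Applying the same argument to it gives the bound for the dual lattice. ∎

**Lemma 4.** There is a constant $C_0$ with the following property. Put
$$K_Q=\{k\in O(d):|k_{dd}|\ge\tfrac12,\ \ |k_1J^rk_d^T|\le C_0Q^{-1/2}\ \ (0\le r<n)\}.$$
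For large $Q$, the set of $ak$ with $k\in K_Q$ and $C_0^{-1}\le y_j/Q\le C_0$ for all $j$ has $\nu$-measure $\gg1$.

*Proof.* Put $M=kJk^{-1}$, so that $M_{jl}=\tau(k^{-1}E_{jl}k)$. By (3.2), (F3) and (4.1),
$$\int|2\pi y_j\mathbf 1_{l=j+1}-QM_{jl}|^2\,d\nu\ll Q\qquad(j<l).$$
By (F3), $\nu(|k_{dd}|\ge\frac12)$ is a positive constant. Chebyshev's inequality therefore gives a set of measure $\gg1$ on which $|k_{dd}|\ge\frac12$ and
$$M_{jl}=O(Q^{-1/2})\quad(l\ge j+2),\qquad M_{j,j+1}=2\pi y_j/Q+O(Q^{-1/2}).\tag{4.2}$$

On this set, $(M^r)_{jd}=O(Q^{-1/2})$ whenever $j<d-r$. Since $(M^r)_{1d}=k_1J^rk_d^T$, it follows that $k\in K_Q$.

Next consider the matrix with columns $M^ne_d^T,\dots,Me_d^T,e_d^T$. By (4.2), it is triangular up to $O(Q^{-1/2})$, and its determinant is $\prod_jM_{j,j+1}^j+O(Q^{-1/2})$. It also equals $k\,(J^nk_d^T,\dots,k_d^T)$, whose determinant is $\pm k_{dd}^d$. As $|M_{j,j+1}|\le1$, we conclude that every $|M_{j,j+1}|\asymp1$. By (4.2), $y_j\asymp Q$. ∎

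## 5. The mass of a short arc

Put $\mathbf n(x)=I+xE_{12}$ and
$$F(x,h)=\sum_{m\ne0}\lambda(|m|)|m|^{-n/2}W(\mathbf a(m)h)\,e(mx).$$

**Lemma 5.** Let $\Phi\ge0$ be measurable on $\mathbb R^d\times\mathbb R^d$, and put $\Phi^\circ(g)=\Phi(e_dg,e_2g^{-T})$. Then
$$\int_H\int_{\mathbb R}|F(x,h)|^2\Phi^\circ(\mathbf n(x)h)\,dx\,dh\le2\int_{\Gamma\backslash G}|\varphi(g)|^2\sum_{\substack{v\in\Lambda_g,\ w\in\Lambda_g^*\\ \text{primitive}}}\Phi(v,w)\,dg.$$

*Proof.* Let $2\le r\le d$. Let $U_r\subset U$ consist of the matrices whose upper left $r\times r$ block is the identity. Let $\Gamma_r\subset SL_r(\mathbb Z)$ consist of the matrices with last row $e_r$ and second column $e_2^T$, embedded in the upper left corner of $\Gamma$. Both groups leave $\Phi^\circ$ invariant on the left.

Put
$$\varphi_r(g)=\int_{[U_r]}\varphi(ug)\overline{\psi(u)}\,du.$$
The group $\Gamma_r$ normalizes $U_r$ and fixes $\psi|_{U_r}$, so $\varphi_r$ is left $\Gamma_r$-invariant. Also $|\varphi_r|$ is left $U_r$-invariant. Define
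$$I_r=\int_{\Gamma_rU_r(\mathbb Z)\backslash G}|\varphi_r|^2\Phi^\circ\,dg.$$

We have $\Gamma_2=1$, and $\varphi_2(\mathbf n(x)h)=F(x,h)$ by (F1). So $I_2$ is the left side of the lemma. We have $\varphi_d=\varphi$, and $\gamma\mapsto(e_d\gamma,e_2\gamma^{-T})$ is at most two-to-one on $\Gamma_d\backslash\Gamma$. So $I_d$ is at most the right side. It remains to show that $I_r\ge I_{r-1}$ for $r\ge3$.

Let $\Gamma'\subset SL_{r-1}(\mathbb Z)$ consist of the matrices with second column $e_2^T$. Then $\Gamma_rU_r(\mathbb Z)=\Gamma'U_{r-1}(\mathbb Z)$, and this group normalizes $U_{r-1}$. In $I_r$ we may therefore replace $|\varphi_r(g)|^2$ by its average over $[U_{r-1}]$. That average is
$$\int_{(\mathbb R/\mathbb Z)^{r-1}}\Big|\varphi_r\Big(\big(I+\textstyle\sum_{j<r}x_jE_{jr}\big)g\Big)\Big|^2dx.$$
For $\gamma\in\Gamma'$, the substitution $x\mapsto\gamma^{-1}x$ on the column $x$ shows that the Fourier coefficient at the frequency $e_{r-1}\gamma$ is $\varphi_{r-1}(\gamma g)$. These frequencies are distinct for distinct cosets in $\Gamma_{r-1}\backslash\Gamma'$. By Bessel's inequality, the average is at least
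$$\sum_{\gamma\in\Gamma_{r-1}\backslash\Gamma'}|\varphi_{r-1}(\gamma g)|^2.$$
Unfolding this sum gives $I_r\ge I_{r-1}$. ∎

Now let $\rho$ be large, let $1\le\rho'\le\rho^{3/2}$, and set
$$Q=\rho^6,\qquad D=Q^{nd/2},\qquad N=D\rho^d,\qquad T_1=\rho\rho'Q^n.\tag{5.1}$$
Let $\mathcal H$ be the set of $ak$ with $k\in K_Q$, $y_1\asymp Q/N$ and $y_2,\dots,y_n\asymp Q$, for any fixed implied constants. On $\mathcal H$ we have $\Delta\asymp D/N=\rho^{-d}$.

**Lemma 6.** We have
$$\int_{\mathcal H}\int_0^1|F|^2\,dx\,dh\ll\rho^d,\qquad\int_{\mathcal H}\int_{|x|\le T_1/N}|F|^2\,dx\,dh\ll\rho^{d-1}\rho'^{2/3}\log\rho.$$

*Proof.* By Parseval and (3.1), the first integral is $\sum_{m\ne0}|\lambda(|m|)|^2\int_{\mathbf a(m)\mathcal H}|W|^2dh$. On $\mathbf a(m)\mathcal H$ we have $|m|\asymp\rho^d\Delta$. By (F2) and (F3), the sum is $\ll\rho^d\int_H|W|^2\Delta\,dh\ll\rho^d$.

For the second integral, let $g=\mathbf n(x)ak$ with $ak\in\mathcal H$ and $|x|\le T_1/N$. Then
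$$a_d\asymp\rho,\qquad a_2\asymp\rho Q^{n-1},\qquad a_1\asymp\rho Q^n/N,$$
and
$$v=e_dg=a_dk_d,\qquad w=e_2g^{-T}=-\frac x{a_1}k_1+\frac1{a_2}k_2.$$
Here $x/a_1\ll\rho'$ and $1/a_2\ll\rho^{-3}$. Since $k\in K_Q$ and $Q^{-1/2}=\rho^{-3}$, the pair $(v,w)$ is admissible for a suitable constant $C$.

Apply Lemma 5 to the indicator function of the admissible pairs. Lemma 1 bounds the resulting sum by $O(Y^d\rho^{d-1}\rho'^{2/3})$, and Lemma 3 bounds the integral of $Y^d|\varphi|^2$. ∎

## 6. Proof of Theorem 2

Put
$$\kappa=\frac{12d-7}{3d(3d-2)},\qquad\text{so that}\qquad\frac{d\kappa}2=\frac23+\delta.$$

**Proposition 7.** Fix $\omega\in C_c^\infty(0,\infty)$ and let $S(t)=S_{N,\omega}(t)=\sum_m\lambda(m)\omega(m/N)m^{-it}$. For $T\ge2$ and $1\le N\le T^{d/2}$,
$$\mathcal I:=\int_{-T}^T|S(t)|^2dt\ll NT+N^{2-\kappa}T^{2/3+\varepsilon}.$$

*Proof.* Put $T_1=T^{1+\varepsilon}$, and define $\rho,Q,D,\rho'$ by (5.1). Thus
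$$N=\rho^{d(3n+1)},\qquad\rho'=T_1\rho^{-6n-1},\qquad\rho'^{2/3}/\rho=N^{-\kappa}T_1^{2/3}.\tag{6.1}$$
The assumption $N\le T^{d/2}$ gives $T\ge\rho^{6n+2}$. Hence $\rho'\ge1$ and $Q\le T$.

The mean value theorem for Dirichlet polynomials gives $\mathcal I\ll NT+N^2$. By (6.1), this suffices if $\rho$ is bounded or if $\rho'>\rho^{3/2}$. We may therefore assume that Lemma 6 applies.

*A dual sequence.* Put
$$\beta(\xi)=\overline{\omega(\xi/N)}\int_{-T}^TS(t)\xi^{it}dt.$$
The definition and Plancherel's theorem give
$$\sum_m\lambda(m)\overline{\beta(m)}=\mathcal I,\qquad\int_0^\infty|\beta^{(r)}(\xi)|^2d\xi\ll(T/N)^{2r}N\mathcal I.\tag{6.2}$$

*A cutoff.* Fix $\chi_0\in C_c^\infty(0,\infty)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[C_0^{-1},C_0]$. Define $W_0(h)=\chi_0(y_1/Q)W(h)$ if $k\in K_Q$ and $C_0^{-1}\le y_j/Q\le C_0$ for $2\le j\le n$. Otherwise put $W_0(h)=0$.

On the support of $W_0$ we have $\Delta\asymp D$. Lemma 4 gives the first estimate below, and (3.2), (F3) and (4.1) give the second:
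$$Z:=\int_HW\overline{W_0}\,dh\gg D^{-1},\qquad\int_H|(y_1\partial_{y_1})^rW_0|^2dh\ll Q^{2r}D^{-1}.\tag{6.3}$$

*The test function.* Put
$$B(x,h)=\int_0^\infty\beta(\xi)\,\xi^{-n/2}\,W_0(\mathbf a(\xi)h)\,e(\xi x)\,d\xi.$$
This is a Schwartz function of $x$, and it vanishes unless $h\in\mathcal H$. Fourier inversion and (3.1) give
$$\int_H\int_{\mathbb R}F\overline B\,dx\,dh=\sum_{m\ge1}\lambda(m)\overline{\beta(m)}\,m^{-n}\int_H(W\overline{W_0})(\mathbf a(m)h)\,dh=Z\mathcal I.\tag{6.4}$$
Next apply Plancherel's theorem in $x$ and Leibniz's rule in $\xi$. By (3.1), (6.2), (6.3) and $Q\le T$,
$$\int_H\int_{\mathbb R}x^{2r}|B|^2\,dx\,dh\ll(T/N)^{2r}\,\frac{N\mathcal I}D\qquad(r\ge0).\tag{6.5}$$
Taking $r$ large, we obtain
$$\int_H\int_{|x|>T_1/N}(1+x^2)|B|^2\,dx\,dh\ll T^{-d}\,\frac{N\mathcal I}D.\tag{6.6}$$

*Conclusion.* Split (6.4) at $|x|=T_1/N$ and apply Cauchy–Schwarz to each part. On the inner range, use the second bound of Lemma 6 and (6.5) with $r=0$. On the outer range, use (6.6) and
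$$\int_{\mathcal H}\int_{\mathbb R}\frac{|F|^2}{1+x^2}\,dx\,dh\ll\rho^d\le T^d,$$
which follows from periodicity and the first bound of Lemma 6. The result is
$$\frac{\mathcal I^2}{D^2}\ll(Z\mathcal I)^2\ll\frac{N\mathcal I}D\,\rho^{d-1}\rho'^{2/3}\log\rho.$$
Since $D\rho^d=N$, this gives $\mathcal I\ll N^2\rho^{-1}\rho'^{2/3}\log\rho$. Now use (6.1). ∎

*Proof of Theorem 2.* Let $T\le|t|\le2T$ with $T$ large. Apply the approximate functional equation [IK, Theorem 5.3 and Proposition 5.4]. The terms with $m>T^{d/2+\varepsilon}$ are negligible. Insert a smooth dyadic partition of unity, and write the weight functions as Mellin integrals on the line $\Re u=\varepsilon$ with the factor $e^{u^2}$. This gives
$$L(\sigma+it,\Pi)\ll1+T^{O(\varepsilon)}\sum_{N=2^j\le T^{d/2+\varepsilon}}N^{-\sigma}\sum_{l=1}^2\int_{|v|\le\log T}|S_{N,\omega_l}(t+v)|\,dv,\tag{6.7}$$
with two fixed weights $\omega_1,\omega_2$. For the dual sum we took complex conjugates and used $T^{d(1/2-\sigma)}N^{\sigma-1}\le T^\varepsilon N^{-\sigma}$.

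Apply Cauchy–Schwarz and Proposition 7, with $3T^{1+\varepsilon}$ in place of $T$. We get
$$\int_{T\le|t|\le2T}|L(\sigma+it,\Pi)|^2dt\ll T^{O(\varepsilon)}\Big(T+T^{2/3}\max_{1\le N\le T^{d/2}}N^{2-2\sigma-\kappa}\Big).$$
The maximum is attained at an endpoint, and $d\kappa/2=\frac23+\delta$. Summing dyadically proves (1.2). Applying Cauchy–Schwarz and Proposition 7 to (6.7) at a single $t$ proves (1.4).

For (1.3), put $\sigma^*=1-(1+\delta)/d$ and let $\sigma^*<\sigma\le1$. The case $\sigma>1$ is trivial. With $X=T^{1/2}$ and $s=\sigma+it$,
$$L(s,\Pi)=\sum_m\lambda(m)m^{-s}e^{-m/X}-\frac1{2\pi i}\int_{\Re u=\sigma^*-\sigma}L(s+u,\Pi)\Gamma(u)X^u\,du.$$
By the mean value theorem, the mean square of the sum over $[-T,T]$ tends to $\sum|\lambda(m)|^2m^{-2\sigma}$. By (1.2) at $\sigma^*$, the mean square of the integral is $\ll T^\varepsilon X^{2(\sigma^*-\sigma)}$, which tends to zero for small $\varepsilon$. This proves (1.3). ∎

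## 7. Proof of Theorem 1

We use the following special case of [LNP, Theorem 1.2].

> Let $F_1,\dots,F_r$ belong to the Selberg class, with Dirichlet coefficients $a_j(\cdot)$. Suppose that, for every $A>0$,
> $$\sum_{p\le x}a_j(p)\overline{a_l(p)}=\mathbf 1_{j=l}\operatorname{li}(x)+O_A\big(x(\log x)^{-A}\big).$$
> Suppose that each $F_j$ satisfies the mean-square formula (1.3) for $\sigma>\sigma_0$, where $\frac12\le\sigma_0<1$. Then $F_1,\dots,F_r$ are jointly universal in $\mathbb D(\sigma_0)$.

By [NT], for each $j\ge1$, $L_j$ is the L-function of a cuspidal representation of $GL_{j+1}(\mathbb A_{\mathbb Q})$. Its local parameters are the symmetric powers of those of $f$. So it is unramified at every prime, has trivial central character, and is tempered at infinity. Together with Deligne's theorem $|\alpha_p|=1$, this places $L_j$ in the Selberg class.

Let $a_j(p)$ be the coefficient of $p^{-s}$ in $L_j$. The prime number theorem for cuspidal L-functions [IK, Theorems 5.13 and 5.42] gives
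$$\sum_{p\le x}a_j(p)\ll x\exp(-c\sqrt{\log x})\qquad(j\ge1),$$
with $c=c(f,j)>0$. Also
$$a_j(p)\overline{a_l(p)}=\sum_{r=0}^{\min(j,l)}a_{j+l-2r}(p),$$
and the term $a_0(p)=1$ occurs exactly when $j=l$. This verifies the condition on primes.

For $j\ge3$, Theorem 2 with $d=j+1$ gives the mean-square formula for $L_j$ when $\sigma>\sigma_j$. For $j\le2$ it is classical when $\sigma>2/3$; see [LNP, §1]. Since $2/3<\sigma_3<\sigma_4<\cdots$, part 1 follows.

For part 2, the factors in (1.1) are distinct members of $L_0,\dots,L_{a+b}$. Given a compact set $K$ and a target $g$, apply part 1 with every $K_j=K$. Take the target $g$ for $L_{a+b}$ and the target $1$ for the other functions. If these approximations are close enough, the product (1.1) is within $\varepsilon$ of $g$ on $K$. ∎
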